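\documentclass[10pt]{extarticle}

\usepackage[left=0.8in,right=0.8in,top=0.8in,bottom=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,indentfirst,microtype,cite}
\usepackage[utf8]{inputenc}
\usepackage[breaklinks]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Claim}{Claim}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\MR}{\xrightarrow[\mathrm{MR}]{}}
\DeclareMathOperator{\spn}{sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A canonical theorem for all finite Euclidean configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a canonical Ramsey theorem for congruent copies of an arbitrary finite set $X\subset\R^d$, Ramsey or not. If $X$ has algebraic coordinates, it reads as follows. Cut $X$ by the spheres centered at the origin. Then every coloring of a space of sufficiently large dimension, with any number of colors, contains a copy of $X$ in which each piece is either monochromatic or consists of points whose colors appear nowhere else in the copy. For general $X$, the squared distance to the origin has to be replaced by a tensor analogue. It follows that spherical colorings and their tensor analogues are the only obstructions in high-dimensional Euclidean Ramsey theory, for each fixed number of colors as well as for an unrestricted number. In particular, we obtain an arithmetic characterization of canonically Ramsey sets. We use it to show that any $d+2$ points in general position in $\R^d$, for instance the vertices of any quadrilateral, form a canonically Ramsey set, although almost none of these sets is Ramsey.
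\end{abstract}

\textbf{Key words:} Euclidean Ramsey theory, canonical Ramsey theorem, spherical colorings

\textbf{Mathematics Subject Classification:} 05D10, 05C55

\section{Introduction}

A \textit{canonical} Ramsey theorem says that, however a large structure is colored and however many colors are used, some copy of a given small structure is colored in one of a few explicit ways. The prototype is the theorem of Erd\H os and Rado~\cite{ER} on complete hypergraphs. Another example is the canonical Hales--Jewett theorem of Pr\"omel and Voigt~\cite{PV}. The goal of this paper is to prove such a theorem for congruent copies in Euclidean space.

Euclidean Ramsey theory goes back to Erd\H os, Graham, Montgomery, Rothschild, Spencer and Straus~\cite{EGMRSS}. We write $\R^n\to(A_1,\dots,A_r)$ if every $r$-coloring of $\R^n$ contains, for some $i$, a congruent copy of $A_i$ in color $i$. When all $A_i$ are equal to $A$, we write $\R^n\xrightarrow{r}A$. A finite set $A$ is \textit{Ramsey} if for every $r$ this holds for some $n$. It was shown in~\cite{EGMRSS} that every Ramsey set lies on a sphere. The proof uses \textit{spherical colorings}, in which the color of $x$ depends only on $|x|$. Such colorings also underlie the dimension-free negative results on the unit progressions $\ell_m=\{1,\dots,m\}$, see~\cite{EGMRSS,CW,CMY}. Recently P\'alv\"olgyi~\cite{Pal} found seven points on a circle that do not form a Ramsey set, and OpenAI~\cite{OpenAI} characterized Ramsey sets by a tensor condition. This condition determines whether \textit{some} finite number of colors suffices to avoid a set in all dimensions. It does not determine what can be avoided with a given number of colors.

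Following Geh\'er, Sagdeev and T\'oth~\cite{GST}, we write $\R^n\MR A$ if every coloring of $\R^n$ contains a copy of $A$ that is monochromatic or \textit{rainbow}, that is, has no repeated color. If this holds for some $n$, then $A$ is \textit{canonically Ramsey}. This property was established for acute and right triangles and squares~\cite{CX}, hypercubes~\cite{GST}, boxes~\cite{Shaw1}, simplices~\cite{GSXY} and products of simplices~\cite{Shaw2}. All these results are contained in the following theorem, which answers a question from~\cite{GST}.

\begin{Theorem}[Sagdeev~\cite{Sag}]\label{th_sag}
Every Ramsey set is canonically Ramsey.
\end{Theorem}

Little is known about the other sets. The progression $\ell_4$ is not canonically Ramsey, since three colors suffice to avoid it~\cite{EGMRSS,CX}. Cheng and Xu~\cite{CX} showed that spherical colorings contain a monochromatic or a rainbow $\ell_3$. Sagdeev~\cite{Sag} announced that $\ell_3$ is canonically Ramsey, sketching an argument that makes several concentric spheres monochromatic in a hypothetical counterexample. He left the characterization of canonically Ramsey sets open. For sets that are not canonically Ramsey, we know of no earlier description of the unavoidable colorings.

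To give one, let $\K$ be the field of real algebraic numbers, and for $x\in\R^n$ put
\[
q(x)=x_1\otimes x_1+\dots+x_n\otimes x_n\in\R\otimes_\K\R .
\]
Concretely, if $x=\sum_j\omega_jx^{(j)}$, where $x^{(j)}\in\K^n$ and the reals $\omega_j$ are linearly independent over $\K$, then $q(x)$ records the dot products $x^{(i)}\cdot x^{(j)}$. The \textit{shells} of a set $X\subset\R^n$ are the nonempty level sets of $q$ on $X$. Each shell lies on a sphere centered at the origin. If $X\subset\K^n$, then the shells of $X$ are exactly its intersections with these spheres.

We call a coloring of $X$ \textit{canonical} if every shell of $X$ is either monochromatic or consists of points whose colors are used only once on $X$. Our main result is the following.

\begin{Theorem}\label{th_main}
For every finite $X\subset\R^d$ there is $n$ with the following property. For every coloring $\chi$ of $\R^n$, with any number of colors, there is an isometric embedding $\varphi\colon\R^d\to\R^n$ such that $\chi\circ\varphi$ is canonical on $X$.
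\end{Theorem}

If $X$ is a single shell, this follows from~\cite{OpenAI} and Theorem~\ref{th_sag}. The new point is that all shells are controlled in the same copy, so that no assumption on $X$ is needed. Shells cannot be replaced by spheres, and both kinds of shells may have to appear together, see Section~\ref{sec_rem}.

Theorem~\ref{th_main} eliminates the dimension from the basic questions of the area. Let $M$ be the additive group generated by the values of $q$. A \textit{profile} of $A=\{a_1,\dots,a_k\}$ is a tuple $(q(a_1')+\tau,\dots,q(a_k')+\tau)$, where $(a_1',\dots,a_k')$ is a congruent copy of $(a_1,\dots,a_k)$ in any dimension and $\tau\in M$.

\begin{Theorem}\label{th_char}
Let $A,A_1,\dots,A_r\subset\R^d$ be finite sets.
\begin{enumerate}
\item[(i)] $A$ is canonically Ramsey if and only if every coloring of $M$ has a monochromatic or a rainbow profile of $A$.
\item[(ii)] $\R^n\to(A_1,\dots,A_r)$ for some $n$ if and only if every $r$-coloring of $M$ has, for some $i$, a profile of $A_i$ in color $i$.
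\end{enumerate}
For sets with algebraic coordinates, both statements remain true if $M$ is replaced by $\R$ and the profiles of a set $A$ by the tuples $(|a|^2+u\cdot a+b)_{a\in A}$, where $u\in\R^d$ and $b\in\R$.
\end{Theorem}

In other words, whatever can be avoided in every dimension can be avoided by a coloring of the form $f(q(x))$, and in the algebraic case by a spherical coloring $f(|x|^2)$. The tuples in the last sentence of the theorem are the solutions of a system of linear equations, one for each affine dependence of $A$. When there is just one dependence, we can say much more, for arbitrary real coordinates.

\begin{Theorem}\label{th_circ}
Let $A$ be a set of $k=d+2$ points that affinely spans $\R^d$. Then $A$ is canonically Ramsey if and only if $\R^n\xrightarrow{k-1}A$ for some $n$. This is always the case if $A$ is in general position, that is, no $d+1$ of its points lie in a hyperplane.
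\end{Theorem}

Thus there are canonically Ramsey sets of every size $k\ge3$ that are not Ramsey. Examples include every quadrilateral that is not cyclic, and every simplex together with an interior point.

\vspace{2mm}
\noindent\textbf{Paper outline.}
Section~\ref{sec_fin} treats a bounded number of colors. It builds on the method of~\cite{OpenAI}, but does not use any result of that paper or Theorem~\ref{th_sag}. Section~\ref{sec_can} removes the bound and proves Theorem~\ref{th_main}. Theorems~\ref{th_char} and~\ref{th_circ} are proved in Section~\ref{sec_app}, and Section~\ref{sec_rem} discusses what remains open.

\section{Finitely many colors}\label{sec_fin}

\subsection{Tame maps}

We shall improve a coloring step by step, so we need embeddings that do not break shells apart. For $x\in\R^n$, let $\spn(x)\subset\R$ be the $\K$-linear span of its coordinates. Call a map $\varphi(x)=Ux+z$ from $\R^d$ to $\R^n$ \textit{tame} if $U$ has entries in $\K$, $U^TU=\lambda I$ for some $\lambda>0$, and $U^Tz=0$. Its \textit{ratio} is $\lambda$ and its \textit{shift} is $q(z)$. Since $\otimes$ is $\K$-bilinear and $U$ has a left inverse over $\K$, we have
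\begin{equation}\label{eq_tame}
q(\varphi(x))=\lambda q(x)+q(z),\qquad \spn(\varphi(x)-\varphi(y))=\spn(x-y).
\end{equation}
Tameness is preserved by composition, by concatenation of maps with a common domain, and by appending constant coordinates.

A \textit{uniform family} is a finite set of tame maps $\R^d\to\R^n$ with a common ratio and a common shift. By~\eqref{eq_tame}, all its members send a given shell into one and the same shell. Composing the members of two uniform families gives a uniform family. In the statements below, $\chi$ is always a coloring of the target space of the family. Multiplying all the maps by $\lambda^{-1/2}\in\K$ does not affect these statements, so we may always take the ratio to be $1$. The maps are then isometric embeddings.

This section is devoted to the following result.

\begin{Proposition}\label{prop_fin}
For every finite $X\subset\R^d$ and $r\in\N$, there is a uniform family $\Phi$ such that for every $r$-coloring $\chi$ there is $\varphi\in\Phi$ for which $\chi\circ\varphi$ is constant on each shell of $X$.
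\end{Proposition}

We first make the coloring invariant under permutations of the coordinates, and then deal with such colorings.

\subsection{Permuting the coordinates}

Let a finite group $G$ act transitively on a finite set $O$. A \textit{pattern} is a nonempty word $w$ over the disjoint union of $O$ and $G$. Its \textit{degree} is the number of letters from $G$. For $o\in O$, let $w(o)$ be the word over $O$ obtained by replacing each letter $g\in G$ by $go$.

\begin{Lemma}\label{lem_group}
For every $r$ there are $m,n\ge1$ such that for every $r$-coloring of $O^n$ there is a pattern $w$ of length $n$ and degree exactly $m$ for which $\{w(o):o\in O\}$ is monochromatic.
\end{Lemma}

Without the prescribed degree, this follows from the Hales--Jewett theorem~\cite{HJ}: for a given alphabet and a given number of colors, every coloring of the words of a sufficiently large length $N$ has a monochromatic combinatorial line. A statement with prescribed degree was conjectured by Leader, Russell and Walters~\cite{LRW} and proved for solvable groups in~\cite{KK}. Its geometric consequence, that transitive sets are Ramsey, is proved in~\cite{OpenAI} and was announced in~\cite{Pal}. We need the combinatorial form as a tool, so we include a proof. The plan is taken from~\cite{OpenAI}: find products in a free group with equal values and very different weights, prepare one for each possible number of variable positions of a line, and realize them by ultrafilters.

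Let $\Gamma$ be the free group on the symbols $[o]$, $o\in O$. A \textit{term} $v$ is an element of the free product of $\Gamma$ with the free group on variables $\xi_g$, $g\in G$. Its \textit{value} $v(o)\in\Gamma$ is obtained by substituting $[go]$ for each $\xi_g$. Its \textit{degree} is the sum of the exponents of the variables. A term is \textit{positive} if it is a product of variables and elements of $\Gamma$.

Let $v^g$ be obtained from $v$ by replacing each $\xi_h$ with $\xi_{hg}$, so that $v^g(o)=v(go)$. Let $\alpha_v$ be the endomorphism of $\Gamma$ given by $[o]\mapsto v(o)$. For terms $u,v$, define $u\circ v$ by applying $\alpha_v$ to the constants of $u$ and replacing each $\xi_g$ with $v^g$. Then
\begin{equation}\label{eq_comp}
(u\circ v)(o)=\alpha_v(u(o)),\qquad \deg(u\circ v)=\deg u\cdot\deg v,
\end{equation}
and $u\circ v$ is positive if $u$ and $v$ are.

\begin{Claim}\label{cl_1}
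There is a term of nonzero degree all of whose values are equal to $1$.
\end{Claim}

\begin{proof}
We use induction on $|O|$. If $O=\{o\}$, take $\xi_1[o]^{-1}$. Let $|O|\ge2$. For distinct $x,y\in O$, let $N_{xy}$ be the normal closure in $\Gamma$ of the elements $[gx][gy]^{-1}$, $g\in G$. Let $N_*$ be the intersection of all the $N_{xy}$.

The quotient $\Gamma/N_{xy}$ is the free group on the smaller transitive $G$-set obtained by identifying $gx$ with $gy$ for all $g$. Applying the induction hypothesis to it and lifting the constants, we get a term $v_{xy}$ of nonzero degree with $\alpha_{v_{xy}}(\Gamma)\subset N_{xy}$. Moreover, every term $v$ satisfies $v(gx)\equiv v(gy)$ modulo $N_{xy}$, and hence $\alpha_v(N_{xy})\subset N_{xy}$. By~\eqref{eq_comp}, the composition $v$ of all the terms $v_{xy}$ has nonzero degree and satisfies $\alpha_v(\Gamma)\subset N_*$.

Let $\gamma_c$ denote the $c$-th member of the lower central series. For each $c$ there is a term $u_c$ of nonzero degree with all values in $\gamma_c(\Gamma)$. Indeed, take $u_1=\xi_1$. Given $u_c$, put $u=\prod_{g\in G}u_c^g$. The action is transitive, so the image of $u(o)$ in the abelian group $\gamma_c(\Gamma)/\gamma_{c+1}(\Gamma)$ does not depend on $o$. We can therefore take $u_{c+1}=u\cdot u(o_0)^{-1}$ for any $o_0\in O$.

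Put $c=|O|$. The term $u_c\circ v$ has nonzero degree and its values lie in $\gamma_c(N_*)$. This group is generated by the iterated commutators $[a_1,\dots,a_c]$ with $a_i\in N_*$. To correct the values one at a time, it suffices to find, for each such commutator and each $x\in O$, a term of degree zero whose value is this commutator at $x$ and $1$ elsewhere.

For $y\ne x$, the values at $x$ of the terms with value $1$ at $y$ form a normal subgroup of $\Gamma$. The terms $\xi_g[gy]^{-1}$ show that it contains $N_{xy}$. List $O\setminus\{x\}$ as $y_1,\dots,y_c$, with one repetition, and choose terms $t_i$ with $t_i(x)=a_i$ and $t_i(y_i)=1$. Then $[t_1,\dots,t_c]$ is as required.
\end{proof}

\begin{Claim}\label{cl_2}
For every $N$ there are $m\ge1$ and positive terms $P_1,\dots,P_N$ that have the same values and satisfy $\deg P_l=m/l$.
\end{Claim}

\begin{proof}
Record the values and the degree of a term as an element of the group $\Gamma^O\times\Z$. Let $\Sigma$ be the monoid of records of positive terms. We use a variant of Mal'cev's semigroup identities. Given positive terms $P,Q$ and $o\in O$, replace the pair $(P,Q)$ by $(PaQ,\,QaP)$, where $a=P(o)^{-1}$. The new terms have equal degrees, agree at $o$, and agree wherever $P$ and $Q$ did. Doing this for each $o$ in turn, we see that any two elements of $\Sigma$ have a common right multiple in $\Sigma$. Hence $\Sigma\Sigma^{-1}$ is a group, and it contains the record of every term.

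By Claim~\ref{cl_1}, there are positive terms $P,Q$ with the same values and with degrees $a<b$. Multiplying both by $\xi_1$, we may assume that $a>0$. By~\eqref{eq_comp}, the terms $P\circ P$ and $Q\circ Q$ again have the same values, and their degrees are $a^2$ and $b^2$. Repeating this, we may assume that $b\ge Na$. Put $s=(b-a)N!$ and $m=Nsa$. For $l\le N$, the number $m/l-sa$ is a multiple of $b-a$ between $0$ and $s(b-a)$. So some product $P_l$ of $s$ factors, each equal to $P$ or $Q$, has degree $m/l$. Its value at $o$ is $P(o)^s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_group}]
Take $N$ from the Hales--Jewett theorem for the alphabet $O$ and $r$ colors. Apply Claim~\ref{cl_2}, and let $f(o)$ be the common value of the $P_l$ at $o$. Given an $r$-coloring of $\Gamma$, give $(o_1,\dots,o_N)\in O^N$ the color of $f(o_1)\cdots f(o_N)$. Take a monochromatic line, say with $l$ variable positions. Put $P_l$ in these positions and the constants $f(o_i)$ in the others. This shows that \textit{for every $r$-coloring of $\Gamma$, some positive term of degree $m$ has all its values of one color}.

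Let $S$ be the semigroup of nonempty words over $O$. We use standard facts on its Stone--\v Cech compactification $\beta S$, see~\cite{HS}. It is a semigroup in which $p\mapsto pp'$ is continuous for all $p'\in\beta S$ and $p\mapsto sp$ is continuous for all $s\in S$. It has an idempotent $e$ such that $e(\beta S)e$ is a group. Let $\iota$ be the homomorphism from $\Gamma$ to this group given by $\iota([o])=eoe$.

Let $E_j\subset(\beta S)^O$ be the closure of the set of tuples $(w(o))_{o\in O}$, where $w$ is a pattern of degree $j$. Then $E_0$ consists of all constant tuples, and the two continuity properties give $E_iE_j\subset E_{i+j}$. It follows that $(\iota(P(o)))_{o\in O}\in E_j$ for every positive term $P$ of degree $j$.

Any $r$-coloring of $S$ extends continuously to $\beta S$ and pulls back to $\Gamma$ through $\iota$. By the above, $E_m$ contains a monochromatic tuple. The monochromatic tuples form an open set, so one of them comes from a pattern of degree $m$. Finally, if no length $n$ satisfied the lemma with this $m$, then the union of the counterexamples over all $n$ would be an $r$-coloring of $S$ with no such pattern.
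\end{proof}

\begin{Lemma}\label{lem_sym}
For every finite $Y\subset\R^e$ and $r\in\N$, there is a uniform family $\Psi$ such that for every $r$-coloring $\chi$ there is $\psi\in\Psi$ for which $\chi\circ\psi$ gives the same color to any two points of $Y$ that differ by a permutation of the coordinates.
\end{Lemma}

\begin{proof}
We use induction on the number of orbits of the symmetric group $S_e$ that meet $Y$, for all $e$ at once. For $Y=\varnothing$ there is nothing to prove. Let $O$ be one of the orbits, and apply Lemma~\ref{lem_group} with $G=S_e$. Every pattern $w$ of length $n$ and degree $m$ defines a tame map $x\mapsto w(x)$ from $\R^e$ to $\R^{en}$. Its ratio is $m$ and its shift is $(n-m)q(o)$, where $o\in O$. If $O'$ is another orbit, then all the points $w(x)$, over all such $w$ and all $x\in O'$, have the same multiset of coordinates. So they lie in a single orbit of $S_{en}$.

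Apply the induction hypothesis to the union of the sets $w(Y\setminus O)$ to get a family $\Psi'$. Given $\chi$, first choose $\psi'\in\Psi'$ for $\chi$, and then choose $w$ for $\chi\circ\psi'$. The maps $\psi'\circ w$ form the required family.
\end{proof}

\subsection{Symmetric colorings -- proof of Proposition~\ref{prop_fin}}

We write multisets of reals as elements of the group ring $\Q[\R]$, whose basis elements $T^b$, $b\in\R$, multiply by the rule $T^bT^{b'}=T^{b+b'}$. A \textit{weighting} is a finitely supported function $\sigma\colon\K^d\times\R\to\Q$. One should think of $\sigma(u,b)$ as the multiplicity, possibly negative, of the coordinate function $x\mapsto u\cdot x+b$. Put
\[
\sigma[x]=\sum_{u,b}\sigma(u,b)\,T^{u\cdot x+b},\qquad C(\sigma)=\sum_{u,b}\sigma(u,b)\,uu^T .
\]
We call $\sigma$ \textit{even} if $\sigma(-u,b)=\sigma(u,b)$ for all $u,b$, and we denote its positive and negative parts by $\sigma^+$ and $\sigma^-$.

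The next lemma is a version for many shells of the two-scale construction in~\cite{OpenAI}. That construction also combines the local algebra of Laurent polynomials with smoothing.

\begin{Lemma}\label{lem_weight}
For every finite $X\subset\R^d$ and $\varepsilon>0$, there is an even weighting $\sigma$ such that $C(\sigma)=I$, $\tr C(\sigma^-)<\varepsilon$, and $\sigma[x]=\sigma[y]$ whenever $x$ and $y$ lie in the same shell of $X$.
\end{Lemma}

\begin{proof}
We may assume that $X=-X$. Evenness can then be achieved at the end by averaging $\sigma(u,b)$ and $\sigma(-u,b)$, so we ignore it. Choose reals $\omega_j$, linearly independent over $\K$, and a number field $F\subset\K$ such that each $x\in X$ can be written as $\sum_j\omega_jx^{(j)}$ with $x^{(j)}\in F^d$. Let $\Tr\colon F\to\Q$ be the field trace. Recall that every $\Q$-linear functional on $F$ has the form $v\mapsto\Tr(\alpha v)$.

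\textit{Step 1: second moments.} We find a finitely supported $\rho\colon F\to\Q$ such that
\begin{equation}\label{eq_rho}
\sum_\alpha\rho(\alpha)\Tr(\alpha v)^2=\Tr(v^2)\ \text{ for all }v\in F,\qquad
\sum_\alpha\rho(\alpha)\alpha^2=1,\qquad
\sum_\alpha|\rho(\alpha)|\alpha^2<1+\frac{\varepsilon}{d}.
\end{equation}
The real algebra $F\otimes_\Q\R$ splits as $\R\times F'$, where the first projection extends the inclusion $F\subset\R$. Put $e=(1,0)$ and extend $\Tr$ linearly. Diagonalizing the trace form of $F'$, we get
\[
\Tr(v^2)=\Tr(ev)^2+\sum_i\pm\Tr(\alpha_iv)^2,\qquad \alpha_i\in\{0\}\times F'.
\]
Replace $e$ and the $\alpha_i$ by nearby elements of the dense subset $F$. As real numbers, these elements are close to $1$ and to $0$, respectively. The error is a small rational quadratic form on $F$. Expand it in a basis, fixed in advance, that consists of forms $\Tr(\beta v)^2$ with $\beta\in F$. Its coefficients are small, so we obtain the first and the third condition in~\eqref{eq_rho}. The second follows from the first by extending scalars and putting $v=e$.

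\textit{Step 2: higher moments.} Let $D$ be the additive group generated by the support of $\rho$. Let $L\subset\R$ be the group generated by the numbers $u\cdot x$ with $u\in D^d$ and $x\in X$. It is free abelian of finite rank, so $R=\Q[L]$ is a ring of Laurent polynomials and is Noetherian. Let $\fm\subset R$ be the ideal of elements with coefficient sum zero. Let $E$ be the set of pairs $(x,y)\in X^2$ with $q(x)=q(y)$, and let $V\subset R^E$ be the submodule generated by the vectors
\[
g_u=(T^{u\cdot x}-T^{u\cdot y})_{(x,y)\in E},\qquad u\in D^d.
\]
By the Artin--Rees lemma~\cite[Chapter~10]{AM}, there is $c\ge3$ such that $V\cap\fm^cR^E\subset\fm V$.

Call $\sum_\alpha\rho(\alpha)\Tr(\alpha v)^i$ the $i$-th moment of $\rho$. Averaging $\rho(\alpha)$ and $\rho(-\alpha)$ kills the first moment. Next, for $j=3,\dots,c-1$ in turn, replace $\rho$ by
\[
\frac{\rho-s^{-j}\rho_s}{1-s^{2-j}},\qquad\text{where }\rho_s(\alpha)=\rho(\alpha/s)\text{ and $s$ is a large integer.}
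\]
This multiplies the $i$-th moment by $(1-s^{i-j})/(1-s^{2-j})$, and it multiplies $\sum|\rho(\alpha)|\alpha^2$ by at most $(1+s^{2-j})/(1-s^{2-j})$. In the end, $\rho$ is still supported on $D$ and satisfies~\eqref{eq_rho}, and its $i$-th moment vanishes for all $1\le i<c$ other than $i=2$.

Let $\nu\colon D^d\to\Q$ be the sum of $d$ copies of $\rho$, one on each coordinate axis. Every homomorphism $\theta\colon L\to\Q$ extends to a $\Q$-linear functional on $\bigoplus_jF\omega_j$. Hence there are $\theta_j\in F$ such that $\theta(u\cdot x)=\Tr(u\cdot x_\theta)$, where $x_\theta=\sum_j\theta_jx^{(j)}$. For $1\le i<c$, the sum $\sum_u\nu(u)\theta(u\cdot x)^i$ is therefore $\Tr(x_\theta\cdot x_\theta)$ if $i=2$, and $0$ otherwise. In either case it depends only on $q(x)$.

A Laurent polynomial $\sum_b f(b)T^b$ lies in $\fm^c$ exactly when it vanishes to order $c$ at the point $(1,\dots,1)$, that is, when $\sum_bf(b)\theta(b)^i=0$ for all $\theta$ and all $0\le i<c$. Thus $\sum_u\nu(u)g_u\in V\cap\fm^cR^E$, and so
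\begin{equation}\label{eq_ar}
\sum_u(\nu(u)-a_u)\,g_u=0
\end{equation}
for some $a_u\in\fm$, only finitely many of which are nonzero.

\textit{Step 3: smoothing.} Let $h$ be the average of $T^b$ over a large box in the lattice $L$. Since $a_u$ has coefficient sum zero, the sum of the absolute values of the coefficients of $ha_u$ tends to $0$ as the box grows. Let $\sigma(u,b)$ be the coefficient of $T^b$ in $h(\nu(u)-a_u)$. By~\eqref{eq_ar}, we have $\sigma[x]=\sigma[y]$ for $(x,y)\in E$. Since $\sum_b\sigma(u,b)=\nu(u)$, we have $C(\sigma)=I$. Finally, for a large enough box,
\[
d+2\tr C(\sigma^-)=\sum_{u,b}|\sigma(u,b)|\,|u|^2\le d\sum_\alpha|\rho(\alpha)|\alpha^2+o(1)<d+\varepsilon .\qedhere
\]
\end{proof}

The negative part of $\sigma$ will be absorbed by a combinatorial line.

\begin{proof}[Proof of Proposition~\ref{prop_fin}]
It suffices to find a family $\Phi$ that works for \textit{symmetric} colorings, in which the color of a point depends only on the multiset of its coordinates. Indeed, we can then compose it with the family given by Lemma~\ref{lem_sym} for $Y=\bigcup_{\varphi\in\Phi}\varphi(X)$, since the coloring of $Y$ produced by that lemma extends to a symmetric one.

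Take $N$ from the Hales--Jewett theorem for the alphabet $X$ and $r^{|X|}$ colors. Take $\sigma$ from Lemma~\ref{lem_weight} with $\varepsilon=1/N$. The matrix $I/N-C(\sigma^-)$ is positive definite with entries in $\K$, so it equals $C(\pi)$ for some nonnegative even weighting $\pi$. Put
\[
\alpha=\sigma^++\pi,\qquad\beta=\sigma^-+\pi,\qquad\eta=\beta-\frac{\alpha}{N+1}.
\]
Then $C(\alpha)=(1+1/N)I$ and $C(\beta)=I/N$, so $C(\eta)=0$. Moreover,
\[
\sigma+l\eta=\Big(1-\frac{l}{N+1}\Big)\alpha+(l-1)\beta\ge0\qquad\text{for }1\le l\le N .
\]
Multiply $\sigma$ and $\eta$ by a positive integer $\lambda$ to make them integral. Extend $q$ additively to $\Z[\R]$ by $q(T^b)=b\otimes b$. Since $\eta$ is even and $C(\eta)=0$, we have
\begin{equation}\label{eq_eta}
q(\eta[x])=\sum_{u,b}\eta(u,b)\,b\otimes b\qquad\text{for all }x .
\end{equation}
The coefficient sums of $\sigma[x]$ and $\eta[x]$ do not depend on $x$ either. Fix a multiset $\tau$ so large that its coefficients stay nonnegative after adding at most one element $\sigma[x]$ and at most $N$ elements $\eta[x_i]$, where $x,x_i\in X$.

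For $1\le l\le N$ and $c=\tau+\eta[x_1]+\dots+\eta[x_{N-l}]$ with $x_i\in X$, define $\varphi_{l,c}(x)$ by listing the numbers $u\cdot x+b$ with multiplicities $(\sigma+l\eta)(u,b)$, followed by the elements of $c$. All these maps have the same number of coordinates. They are tame of ratio $\lambda$, because $\sigma+l\eta$ is even and $C(\sigma+l\eta)=\lambda I$. By~\eqref{eq_eta}, they all have the shift $q(\tau)+\sum(\sigma+N\eta)(u,b)\,b\otimes b$. So they form a uniform family.

Given a symmetric $r$-coloring $\chi$, color each word $(x_1,\dots,x_N)\in X^N$ by the function
\[
X\ni x\mapsto\chi\big(\sigma[x]+\eta[x_1]+\dots+\eta[x_N]+\tau\big).
\]
A monochromatic line gives $l$ and $c$ such that, for each $x\in X$, the color $\chi(\sigma[x]+l\eta[y]+c)$ does not depend on $y\in X$. Fix $x_0\in X$. Then
\[
\chi(\varphi_{l,c}(x))=\chi(\sigma[x]+l\eta[x]+c)=\chi(\sigma[x]+l\eta[x_0]+c),
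\]
and the right-hand side depends only on the shell of $x$.
\end{proof}

\section{Arbitrarily many colors}\label{sec_can}

Tame maps alone cannot prove Theorem~\ref{th_main}, since they preserve the coloring of $\R^n$ by the cosets of $H^n$ for any $\K$-subspace $H\subset\R$. We first prove a dichotomy that allows for such colorings, and we remove them in Section~\ref{sec_final}.

Let $t\in M$, and let $H\ne\{0\}$ be a finite-dimensional $\K$-subspace of $\R$. The \textit{$H$-classes} of a set of points are the classes of the relation $\spn(x-y)\subset H$. We say that a coloring of $X$ is
\begin{itemize}\setlength{\itemsep}{0pt}
\item \textit{$(t,H)$-merged} if $x,y\in X$ have the same color whenever $q(x)=q(y)=t$ and $\spn(x-y)\subset H$;
\item \textit{$(t,H)$-separated} if $x,y\in X$ have different colors whenever $q(y)=t$ and $\spn(x-y)\supset H$.
\end{itemize}

\begin{Proposition}\label{prop_dich}
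For every finite $X\subset\R^d$ and every finite list of pairs $(t,H)$, there is a uniform family $\Phi$ with the following property. For every coloring $\chi$ there is $\varphi\in\Phi$ such that, for each pair on the list, $\chi\circ\varphi$ is $(t,H)$-merged or $(t,H)$-separated on $X$.
\end{Proposition}

\subsection{Two lemmas}

Fix $X$, $t$ and $H$, and put
\[
Y=\{y\in X:q(y)=t\},\qquad P=\{(x,y)\in X\times Y:\spn(x-y)\supset H\}.
\]
The first lemma turns a copy of $X$ about $x$ so that $y$ runs through a prescribed small set. Copies that share a point were used in a similar way in~\cite{Moore,Sag}. Here the maps must also be tame.

\begin{Lemma}\label{lem_pivot}
Suppose that $P\ne\varnothing$, and let $Z$ be a finite nonempty subset of a shell of $\R^e$. For every sufficiently small positive $\varepsilon\in\K$, there are a vector $p$ and tame maps $\varphi_{x,y,z}$ of ratio $1$, where $(x,y)\in P$ and $z\in Z$, such that $\varphi_{x,y,z}(y)=(\varepsilon z,p)$, while $\varphi_{x,y,z}(x)$ depends on $z$ only through its $H$-class.
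\end{Lemma}

\begin{proof}
Let $W\subset\R$ be a finite-dimensional $\K$-space containing $H$ and all coordinates of the points of $X$ and $Z$. Functionals $\xi,\eta\in W^*$ act on vectors coordinatewise. Knowing $q(x)$ is the same as knowing the quadratic form $|\xi(x)|^2$ on $W^*$. Likewise, we attach to a pair $(x,y)$ the form $|\xi(x)+\eta(y)|^2$ on $W^*\times W^*$. Positive elements of $\K$ have square roots in $\K$, so the usual facts on Gram matrices apply. Namely, every positive semidefinite form comes from a pair of vectors in $W^n$ if $n\ge2\dim W$, and two vectors, or two pairs, in $W^n$ with the same form differ by an orthogonal matrix over $\K$. Fix $n=d+2\dim W$. Let $w$ be a vector that lists a basis of $W$.

For $z\in Z$, let $\Pi_z$ be the matrix of the orthogonal projection of $\K^e$ onto $\{\eta(z):\eta\in W^*,\ \eta|_H=0\}$. Put $c_z=\Pi_zz$ and $s_z=z-c_z$. Then $\xi(c_z)\cdot\eta(s_z)=0$ for all $\xi,\eta$, and $\eta(s_z)=0$ if $\eta|_H=0$.

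Suppose that $z,z'$ lie in one $H$-class. If $\eta|_H=0$, then $\eta(z)=\eta(z')$, so $\Pi_z=\Pi_{z'}$. Also $\xi(z)\cdot\eta(z)=\xi(z')\cdot\eta(z')$ for all $\xi$, because $q(z)=q(z')$. Hence $\Pi_z\xi(z-z')=0$ for all $\xi$. It follows that $c_z=c_{z'}$, and then that $q(s_z)=q(z)-q(c_z)=q(s_{z'})$.

For $(x,y)\in P$ and $z\in Z$, consider the quadratic form
\begin{equation}\label{eq_form}
|\xi(x)+\eta(y)|^2+|(\xi+\eta)(w)|^2-\varepsilon^2|\xi(c_z)+\eta(z)|^2 .
\end{equation}
The last square equals $|(\xi+\eta)(c_z)|^2+|\eta(s_z)|^2$, so it depends on $z$ only through its $H$-class. If the first two squares vanish, then $\xi=-\eta$ and $\eta$ vanishes on $\spn(x-y)\supset H$, so the last square vanishes too. Thus all the forms~\eqref{eq_form} are positive semidefinite for small $\varepsilon$.

Realize each of these forms by a pair $(x',p)$ in $W^n$. Putting $\xi=0$, we see that $q(p)=t+q(w)-\varepsilon^2q(z)$ is the same for all the forms, so we may use the same $p$ throughout. The pairs $\big((x,w,0),(y,w,0)\big)$ and $\big((\varepsilon c_z,x'),(\varepsilon z,p)\big)$ in $W^{e+n}$ have the same form. Let $U$ be an orthogonal matrix over $\K$ taking the first pair to the second, and put $\varphi_{x,y,z}(v)=U(v,w,0)$.
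\end{proof}

The second lemma is the product argument of~\cite{EGMRSS}, applied to partitions. Related arguments appear in~\cite{GST,Shaw1,GSXY,Shaw2,Sag}.

\begin{Lemma}\label{lem_prod}
Let $S$ be a finite subset of a shell of $\R^e$, and let $L\in\N$. There is a uniform family $\Theta$ of maps on $(\R^e)^L$ such that for every coloring $\chi$ there are $\theta\in\Theta$ and equivalence relations $\sim_1,\dots,\sim_L$ on $S$ with the following property. Two points of $S^L$ that differ only in the $j$-th entry have the same color under $\chi\circ\theta$ if and only if their $j$-th entries are $\sim_j$-equivalent.
\end{Lemma}

\begin{proof}
For $j=1,\dots,L$ in turn, apply Proposition~\ref{prop_fin} to $S$ to get a family $\Theta_j$ of ratio $1$, and put $S_j=\bigcup_{\theta\in\Theta_j}\theta(S)$. The number of colors used at step $j$ is the number of partitions of $S_1\times\dots\times S_{j-1}\times S^{L-j}$. The product maps $\theta_1\times\dots\times\theta_L$ with $\theta_j\in\Theta_j$ form a uniform family $\Theta$.

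Given $\chi$, choose $\theta_L,\dots,\theta_1$ in this order. To choose $\theta_j$, color each point $s$ of its target space by the partition that $\chi$ induces on
\[
S_1\times\dots\times S_{j-1}\times\{s\}\times\theta_{j+1}(S)\times\dots\times\theta_L(S),
\]
and make $\theta_j(S)$ monochromatic. Now suppose that two points of $S^L$ share an entry. Changing this entry in the same way in both points does not affect whether their colors are equal. The lemma follows by changing the shared entries one at a time.
\end{proof}

\subsection{The dichotomy -- proof of Proposition~\ref{prop_dich}}

It is enough to treat a single pair. Indeed, suppose that a family $\Phi$ with ratio $\lambda$ and shift $\tau$ handles the first pair. Apply induction to the set $\bigcup_{\varphi\in\Phi}\varphi(X)$ and the pairs $(\lambda t+\tau,H)$, where $(t,H)$ runs over the rest of the list. By~\eqref{eq_tame}, both alternatives pull back along every $\varphi\in\Phi$, so the composition of the two families handles the whole list.

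Fix $(t,H)$, and let $Y$ and $P$ be as above. Put $m=|P|$. If $m=0$, then every coloring is $(t,H)$-separated, so assume that $m\ge1$. Let $\Psi$ be a family of ratio $1$ given by Proposition~\ref{prop_fin} for $Y$ and $m$ colors. The set $Z=\bigcup_{\psi\in\Psi}\psi(Y)$ lies in a shell. Apply Lemma~\ref{lem_pivot} to it with $\varepsilon=k^{-1/2}$, where $k$ is a large integer. Write $\hat z=(\varepsilon z,p)$ and $\hat\psi(v)=(\varepsilon\psi(v),p)$. The maps $\hat\psi$ are tame of ratio $1/k$.

Let $S$ be the union of the sets $\varphi_{x,y,z}(Y)$. Each of these sets lies in a shell and contains $\hat z$. So $S$ contains all the points $\hat z$, and $q$ takes a single value $t'$ on $S$. Fix $s_0\in S$ and put $L=(k+1)m$. Let $\Phi_0$ consist of all maps on $\R^d$ made of $L$ blocks, where either
\begin{itemize}\setlength{\itemsep}{0pt}
\item $km$ blocks are of the form $\hat\psi$ and the others are the constant $s_0$, or
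\item $m$ blocks are of the form $\varphi_{x,y,z}$ and the others are the constant $s_0$.
\end{itemize}
All these maps are tame of ratio $m$ and send $Y$ into $S^L$. Hence they all have the shift $Lt'-mt$, and $\Phi_0$ is uniform. We show that its composition with the family $\Theta$ from Lemma~\ref{lem_prod} is as required.

Given $\chi$, take $\theta$ and $\sim_1,\dots,\sim_L$ from that lemma. Below, colors refer to $\chi\circ\theta$. Call an index $j$ \textit{poor} if, for each $H$-class of $Z$, the corresponding points $\hat z$ meet at most $m$ classes of $\sim_j$. Otherwise call it \textit{rich}.

Suppose that there are at least $km$ poor indices. For a poor $j$, number the $\sim_j$-classes met by each $H$-class with distinct elements of $[m]$. This defines an $m$-coloring of $Z$, so there is $\psi_j\in\Psi$ such that $\psi_j(Y)$ receives a single number. If $x,y\in Y$ and $\spn(x-y)\subset H$, then $\psi_j(x)$ and $\psi_j(y)$ lie in one $H$-class, and hence $\hat\psi_j(x)\sim_j\hat\psi_j(y)$. Let $\varphi\in\Phi_0$ have the block $\hat\psi_j$ at $km$ poor indices $j$. Changing one block at a time, we see that $\varphi(x)$ and $\varphi(y)$ have the same color. So the resulting coloring of $X$ is $(t,H)$-merged.

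Otherwise there are at least $m$ rich indices, and we use a union bound as in~\cite[Proposition~2]{GST}. Assign to each $(x,y)\in P$ its own rich index $j$. Take $m+1$ points $z$ of one $H$-class for which the $\hat z$ are pairwise $\sim_j$-inequivalent, and choose one of them, $z_j$, uniformly at random. Make these choices independently, and let $\varphi\in\Phi_0$ have the block $\varphi_{x,y,z_j}$ at the index $j$.

Fix $(x,y)\in P$ and all the choices except the corresponding $z_j$. The point $\varphi(x)$ is now determined, while $\varphi(y)$ ranges over $m+1$ points of $S^L$ with pairwise different colors. So $\varphi(x)$ and $\varphi(y)$ have the same color with probability at most $1/(m+1)$. Since $|P|=m$, some outcome gives a $(t,H)$-separated coloring of $X$. \qed

\subsection{Removing the subspaces -- proof of Theorem~\ref{th_main}}\label{sec_final}

Put $J=2|X|+1$. We construct finite-dimensional $\K$-spaces $\K=H_1\subset H_2\subset\dots\subset H_{J+1}$ and linear isometric embeddings $\psi_1,\dots,\psi_J$ of $\R^d$ that send shells into shells and satisfy
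\begin{equation}\label{eq_chain}
H_i\subset\spn(\psi_i(x)-\psi_i(y))\subset H_{i+1}\qquad\text{for all distinct }x,y\in X .
\end{equation}
Given $H_i$, choose a nonzero coordinate $\delta$ of each difference $x-y$, and list all the numbers $h/\delta$, where $h$ runs over a basis of $H_i$. Multiply them by a small positive rational and append one more number, so that the resulting list $\alpha_1,\dots,\alpha_s$ satisfies $\sum\alpha_j^2=1$. Put $\psi_i(x)=(\alpha_1x,\dots,\alpha_sx)$. Then the first inclusion in~\eqref{eq_chain} holds, and we choose $H_{i+1}$ to satisfy the second. Shells go into shells because $q(\psi_i(x))=\big(\sum_j\alpha_j\otimes\alpha_j\big)q(x)$ in the ring $\R\otimes_\K\R$.

Let $D=\{q(\psi_i(x)):i\in[J],\,x\in X\}$, and consider the random element $\tau=\sum_{g\in D}n_gg$, where the $n_g$ are independent and uniform in $[J]$. For each $g\in D$, the distributions of $\tau$ and $\tau+g$ differ by at most $1/J$ in total variation. Every possible value of $\tau$ equals $q(w_\tau)$ for some vector $w_\tau$, obtained by concatenation. After padding with zeros, the points $(\psi_i(x),w_\tau)$, over all $i$, $x$ and $\tau$, form a finite set $X'$ in one space.

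Apply Proposition~\ref{prop_dich} to $X'$ and all pairs $(t,H_i)$ with $t\in q(X')$ and $i\le J+1$, taking the ratio to be $1$. Let $\R^n$ be the target space of the resulting family. Given a coloring $\chi$ of $\R^n$, take $\varphi$ as in the proposition and color $X'$ by $\chi\circ\varphi$. For $t\notin q(X')$, both alternatives hold vacuously.

Call $t\in M$ \textit{$i$-bad} if this coloring is neither $(t,H_i)$-separated nor $(t,H_{i+1})$-merged. Each $t$ is $i$-bad for at most one $i$. Indeed, let $t$ be $j$-bad and let $i<j$. Since $H_{i+1}\subset H_j$, the coloring is not $(t,H_{i+1})$-separated. So it is $(t,H_{i+1})$-merged, and $t$ is not $i$-bad.

Choose $i\in[J]$ uniformly and independently of $\tau$. Then $\tau$ is $i$-bad with probability at most $1/J$. Hence for each $x\in X$, the element $q(\psi_i(x))+\tau$ is $i$-bad with probability at most $2/J$. Since $J>2|X|$, we can fix $i$ and $\tau$ for which none of these elements is $i$-bad.

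The isometric embedding $x\mapsto(\psi_i(x),w_\tau)$ sends each shell of $X$ into a shell $\{q=t\}$ of $X'$ with $t$ not $i$-bad. If the coloring is $(t,H_{i+1})$-merged, then by~\eqref{eq_chain} this shell of $X$ is monochromatic. If it is $(t,H_i)$-separated, then by~\eqref{eq_chain} each point of this shell differs in color from all other points of $X$. So the composition of this embedding with $\varphi$ induces a canonical coloring of $X$. \qed

\section{Canonically Ramsey sets}\label{sec_app}

\subsection{Profiles -- proof of Theorem~\ref{th_char}}

The `only if' parts follow by considering the colorings $f\circ q$ of $\R^n$, where $f$ is a coloring of $M$.

For the converse, note that the space of $r$-colorings of $M$ and the space of all partitions of $M$ are compact. So in both (i) and (ii), some finite list of profiles already has the stated property. The property is preserved if we add one element of $M$ to all entries of all these profiles. Sums of values of $q$ are values of $q$, and every element of $M$ is a difference of two such values. We may therefore assume that the element $\tau$ of each profile on the list is a value of $q$. After appending constant coordinates, each profile is then just the tuple of values of $q$ on a copy of the corresponding set. Place all these copies in one space by padding with zeros, and let $X$ be their union.

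For (ii), apply Proposition~\ref{prop_fin} to $X$ with ratio $1$. The resulting coloring of $X$ has the form $f\circ q$ for an $r$-coloring $f$ of $M$, so one of the copies has the required color.

For (i), apply Theorem~\ref{th_main} to get a canonical coloring of $X$. If the shell $\{q=t\}$ of $X$ is monochromatic, let $f(t)$ be its color. Give every other $t\in M$ a new color of its own. One of our profiles is monochromatic or rainbow under $f$. If it is monochromatic in an old color, then so is the corresponding copy of $A$. If it is monochromatic in a new color, then the copy lies in a single shell that is not monochromatic, so the copy is rainbow. If the profile is rainbow, then the points of the copy that lie in monochromatic shells have distinct colors, and the colors of its other points are used only once on $X$. So the copy is again rainbow.

Finally, suppose that the coordinates are algebraic. Every isometric embedding $\varphi$ satisfies $|\varphi(a)|^2=|a|^2+u\cdot a+b$ for some $u$ and $b$, so the colorings $f(|x|^2)$ give the `only if' parts. Conversely, fix a $\K$-linear projection $\pi\colon\R\to\K$. Given a coloring $f$ of $M$, color each $s\in\R$ by $f(\pi(s)\otimes1)$. The map $s\mapsto\pi(s)\otimes1$ sends the tuple $(|a|^2+u\cdot a+b)_{a\in A}$ to a profile that comes from the copy $A+\pi(u)/2$. Hence the condition on $\R$ implies the condition on $M$. \qed

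\subsection{Sets of $d+2$ points -- proof of Theorem~\ref{th_circ}}

We use basic facts on joinings and the Kronecker factor, see~\cite{Gl}, and the following classical result. In this subsection, $|S|$ is the Haar probability measure of a subset $S$ of a compact group, and characters take values in $\R/\Z$.

\begin{Theorem}[Kneser~\cite{Kn}]\label{th_kn}
Let $S,S'$ be $\sigma$-compact sets of positive measure in a compact connected abelian group. Then $|S+S'|\ge\min(1,|S|+|S'|)$. If $|S+S'|=|S|+|S'|<1$, then, up to null sets, $S$ and $S'$ are preimages of two arcs under the same nonzero character.
\end{Theorem}

The preimage of an arc of length strictly between $0$ and $1$ determines the character up to sign. Indeed, its Fourier transform is supported on the multiples of the character and is nonzero at the character itself.

Let $A=\{a_1,\dots,a_k\}$ be as in Theorem~\ref{th_circ}. Up to a scalar, $A$ has a unique affine dependence. Let its support be $\{a_1,\dots,a_m\}$. Then $m\ge3$, and $m=k$ if $A$ is in general position.

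Let $F\subset\R$ be a countable real closed field containing the coordinates of $A$. Let $M_0\subset M$ be the countable divisible group generated by the tensors $v\otimes w+w\otimes v$ with $v,w\in F$. It acts by translations on the space $\Omega=[k]^{M_0}$ of its $k$-colorings. Let $\mu$ be an ergodic invariant probability measure on $\Omega$, and put $U_j=\{\omega\in\Omega:\omega(0)=j\}$. We say that a sequence of $k$ colors \textit{occurs} if some coloring in the support of $\mu$ assigns it to some profile of $A$ with entries in $M_0$.

\begin{Lemma}\label{lem_erg}
\textup{(i)} If $\mu(U_j)>1/m$, then $(j,\dots,j)$ occurs. \textup{(ii)} If $\mu(U_j)>0$ for all $j\in[k]$, then some permutation of $(1,\dots,k)$ occurs.
\end{Lemma}

\begin{proof}
\textit{Step 1: a random profile.} Let $\cH\subset M_0^k$ be the group generated by the tuples $(\ell(a_i)\otimes w+w\otimes\ell(a_i))_{i=1}^k$, where $w\in F$ and $\ell$ is an affine function over $F$. It contains the constant tuples. An affine function can take arbitrary values on affinely independent points. Hence $\cH$ projects onto $M_0^{k-1}$ when any one of the first $m$ coordinates is deleted. It also contains all tuples supported on the last $k-m$ coordinates, since for $i>m$ the point $a_i$ lies outside the affine hull of the others.

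Every finite subset of $\cH$ has a translate in $M_0^k$ that consists of profiles. To see this, write its elements $h$ in the form $h_i=\sum_{j=1}^s(\ell_j(a_i)\otimes w^h_j+w^h_j\otimes\ell_j(a_i))$ with a common list $\ell_1,\dots,\ell_s$. For a small rational $\varepsilon>0$, the functions $\varepsilon\ell_j$ are the first $s$ coordinates of an isometric embedding $\varphi$ defined over $F$. Adding $w^h_j/\varepsilon$ to these coordinates changes $q(\varphi(a_i))$ by $h_i$ plus a term independent of $i$. So each tuple $(q(\varphi(a_i))+h_i)_i$ is a profile.

Take a F\o lner sequence in $\cH$, and translate each of its members so that it consists of profiles. Choose $(t_1,\dots,t_k)$ uniformly from such a translate, choose $\omega$ according to $\mu$, and form the tuple of translates of $\omega$ by $t_1,\dots,t_k$. Let $\lambda$ be a weak limit point of the resulting distributions on $\Omega^k$. It is $\cH$-invariant and its marginals are equal to $\mu$. A sequence $(j_1,\dots,j_k)$ occurs whenever $\lambda(U_{j_1}\times\dots\times U_{j_k})>0$.

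Suppose that a subgroup of $\cH$ vanishes on some coordinates and projects onto $M_0$ in another one. By ergodicity, the latter coordinate is then $\lambda$-independent of the former ones. So any two coordinates are independent, and each of the last $k-m$ coordinates is independent of all the others together. We may therefore project $\cH$ and $\lambda$ to the first $m$ coordinates. In case (ii), we also merge the colors $m,\dots,k$ into one. It is then enough to show that some permutation of $(1,\dots,m)$ has positive measure. Indeed, in that case some $m$ distinct original colors appear with positive measure, and the last $k-m$ coordinates can receive the unused colors.

\textit{Step 2: passing to a compact group.} Let $Z$ be the Kronecker factor of $(\Omega,\mu)$. It is a compact metrizable abelian group, and it is connected because $M_0$ is divisible. Let $u_j\colon Z\to[0,1]$ be the conditional expectation of the indicator of $U_j$.

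Let $f_1,\dots,f_m$ be bounded functions on $\Omega$ with $f_1$ orthogonal to $L^2(Z)$. The subgroup $\cH'\subset\cH$ of tuples that vanish in the coordinates $3,\dots,m$ projects onto $M_0$ in the first coordinate. Since $f_1$ is orthogonal to all eigenfunctions, $f_1\otimes f_2$ is orthogonal to all $\cH'$-invariant functions in $L^2(\mu\times\mu)$. The conditional expectation of $f_3\otimes\dots\otimes f_m$, given the first two coordinates, is such a function. Hence $\int f_1\otimes\dots\otimes f_m\,d\lambda=0$. The same applies to each coordinate, so
\[
\lambda(U_{j_1}\times\dots\times U_{j_m})=\int u_{j_1}(z_1)\cdots u_{j_m}(z_m)\,d\lambda_Z ,
\]
where $\lambda_Z$ is the image of $\lambda$ on $Z^m$.

The measure $\lambda_Z$ is invariant under the closure $\overline\cH$ of the image of $\cH$ in $Z^m$. So it is an average of the Haar measures on the cosets of $\overline\cH$. The group $C=Z^m/\overline\cH$ is compact and connected. Write the quotient map as $\pi_1(z_1)+\dots+\pi_m(z_m)$. Each $\pi_i\colon Z\to C$ is onto, because $\overline\cH$ projects onto the other $m-1$ coordinates. Also $\sum_i\pi_i=0$, because $\overline\cH$ contains the diagonal. Let $g_i\colon C\to[0,1]$ be the average of $u_{j_i}$ over the fibers of $\pi_i$. Then the integral of $\prod_iu_{j_i}(z_i)$ over the coset $b\in C$ equals
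\begin{equation}\label{eq_conv}
(g_1*\dots*g_m)(b).
\end{equation}
Assume that the lemma fails. Then there is $b\in C$ at which~\eqref{eq_conv} vanishes for the constant sequence in case (i), and for all permutations simultaneously in case (ii).

\textit{Step 3: Kneser's theorem.} Consider one of these sequences. Choose symmetric neighborhoods shrinking to $0\in C$ along which almost every point of each set $\{g_i>0\}$ is a density point. This is possible because a sequence converging in $L^1$ has a subsequence converging almost everywhere. Let $S_i$ be a $\sigma$-compact set of such points that has full measure in $\{g_i>0\}$. Then $g_1*g_2$ is continuous and positive on $S_1+S_2$. By induction, \eqref{eq_conv} is positive on $S_1+\dots+S_m$. So $b-S_m$ is disjoint from $S_1+\dots+S_{m-1}$, and Theorem~\ref{th_kn} gives
\[
1\ge|S_1+\dots+S_{m-1}|+|S_m|\ge\sum_i|S_i|\ge\sum_i\int g_i=\sum_i\mu(U_{j_i}).
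\]
In case (i), this is a contradiction.

In case (ii), equality holds throughout, for every order of the summands. So $g_i$ is the indicator of $S_i$ almost everywhere, and $|S_i+S_{i'}|=|S_i|+|S_{i'}|<1$ for $i\ne i'$. Thus for each permutation $\sigma$, the sets $S_i$ are preimages of arcs under a single character $\kappa_\sigma$ of $C$. Since $g_i$ takes only the values $0$ and $1$, we have $u_{\sigma(i)}=g_i\circ\pi_i$. So each $u_j$ is the indicator of the preimage of an arc under a character $\psi_j$ of $Z$, and
\[
\kappa_\sigma\circ\pi_i=\pm\psi_{\sigma(i)}\qquad\text{for all $\sigma$ and $i$.}
\]
Two permutations that differ by a transposition agree at some $i$, because $m\ge3$. As $\pi_i$ is onto, their characters agree up to sign. We may therefore take all $\kappa_\sigma$ equal to one character $\kappa$. It follows that all $\psi_j$ agree up to sign with one character $\psi$, and that $\kappa\circ\pi_i=\epsilon_i\psi$ with $\epsilon_i=\pm1$. Both signs appear, since $\sum_i\pi_i=0$ and $Z$ is connected.

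Now $u_j$ is the indicator of $\psi^{-1}(I_j)$ for an arc $I_j$. These arcs tile the circle, because $\sum_ju_j=1$. In particular, their midpoints $c_j$ are distinct. The expression~\eqref{eq_conv} is the convolution of the indicators of the arcs $\epsilon_iI_{\sigma(i)}$, evaluated at $\kappa(b)$. The lengths of the arcs add up to $1$, so this convolution vanishes at only one point of the circle. Hence
\[
\kappa(b)=\tfrac12+\sum_i\epsilon_ic_{\sigma(i)}\qquad\text{for all }\sigma .
\]
Exchanging any two colors $j,j'$ between two positions of opposite sign, we get $2(c_j-c_{j'})=0$ in $\R/\Z$. This leaves room for only two distinct midpoints, whereas $m\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_circ}]
A coloring with $k-1$ colors has no rainbow copy of $A$, so the condition is necessary.

Conversely, suppose that $\R^n\xrightarrow{k-1}A$ but $A$ is not canonically Ramsey. By Theorem~\ref{th_char}(i), some coloring $f$ of $M$ has no monochromatic and no rainbow profile of $A$. By Theorem~\ref{th_char}(ii) and compactness, there is a finite $B\subset M$ such that every $(k-1)$-coloring of $B$ has a monochromatic profile. So $f$ takes at least $k$ values on every translate of $B$. Choose $F$ so that $B\subset M_0$.

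Send each color of $f$ to an independent uniformly random element of $[k]$. This creates no rainbow profiles, and each translate of $B$ receives all $k$ colors with probability at least $k^{-k}$. Averaging over translations along a F\o lner sequence of $M_0$, we get an invariant measure on the closed set of $k$-colorings of $M_0$ with no rainbow profile. Under this measure, $B$ receives all $k$ colors with positive probability. The same holds for some ergodic component $\mu$, and then $\mu(U_j)>0$ for all $j$. This contradicts Lemma~\ref{lem_erg}(ii).

Finally, let $A$ be in general position, so that $m=k$. Suppose that $\R^n\xrightarrow{k-1}A$ fails for all $n$. By Theorem~\ref{th_char}(ii), the closed invariant set of $(k-1)$-colorings of $M_0$ with no monochromatic profile is nonempty. It carries an ergodic measure $\mu$, and $\mu(U_j)\ge1/(k-1)$ for some $j$. This contradicts Lemma~\ref{lem_erg}(i).
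\end{proof}

\section{Concluding remarks}\label{sec_rem}

\noindent\textbf{Tightness of Theorem~\ref{th_main}.}
Both kinds of shells may be forced in the same copy. Take a red--blue coloring of $\R^n$ with no monochromatic $\ell_6$, see~\cite{EGMRSS}, and give each blue point a color of its own. In every copy of $X=\{\pm1,\dots,\pm6\}\subset\R$, each half contains a red point and a point that is not red. If the copy is colored canonically, then one of its two-point shells is monochromatic and another is not.

Also, shells cannot be replaced by spheres. Any finite subset of a circle lies in a subset of that circle with more than $r$ points, so the modified theorem would make it Ramsey. This is false by~\cite{Pal}.

\vspace{2mm}
\noindent\textbf{Canonical types.}
Finite sets are divided in~\cite{GST} into three types. A set is of type 1 if a bounded number of colors suffices to avoid its monochromatic and rainbow copies in all dimensions, of type 2 if it is canonically Ramsey, and of type 3 otherwise. Theorem~\ref{th_circ} gives non-Ramsey sets of type 2 of every size $k\ge3$, and it excludes type 3 for sets with a single affine dependence. Type 1 does occur among these sets. For example, the coloring $\lfloor|x|^2\rfloor \bmod 4$ avoids $\ell_3$, see~\cite{EGMRSS}, so every five-point set that contains $\ell_3$ is of type 1.

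We do not know whether sets of type 3 exist. Theorem~\ref{th_char} turns this into a question on colorings of an abelian group. Its criterion is not a finite test, however, and we do not know whether one can decide if a given set with rational coordinates is canonically Ramsey.

\vspace{2mm}
\noindent\textbf{Progressions.}
Two colors suffice to avoid $\ell_6$ in all dimensions, while $\R^4\xrightarrow{2}\ell_4$ by a result of Hoff, Hu and Liu~\cite{HHL}. By Theorem~\ref{th_char}, the relation $\R^n\xrightarrow{2}\ell_5$ holds for large $n$ if and only if every $2$-coloring of $\R$ has a monochromatic set of the form $\{i^2+ui+b:1\le i\le5\}$. If this is true, then it has a finite certificate in one dimension. The same applies to the open asymmetric cases in~\cite{CMY,HHL}.

\vspace{2mm}
\noindent\textbf{Quantitative bounds.}
The proof of Lemma~\ref{lem_group} uses ultrafilters, so we obtain no explicit bound on $n$ in Theorem~\ref{th_main}. It would be interesting to find one, and to decide whether a single dimension $n$ satisfies $\R^n\MR A$ for all quadrilaterals $A$.

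\end{document}
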